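\documentclass[12pt]{amsart}
\usepackage{fullpage,tikz-cd,amsmath,amssymb}
\title{Hurwitz spaces and the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\newcommand{\mH}{\mathcal H}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\CHur}{\mathrm{CHur}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}
\begin{abstract}
We study the stable homology of the Hurwitz spaces of simply branched covers of degree $d$ at the primes dividing $d!$, which the theorem of Landesman and Levy leaves open. For large $d$, we determine it integrally in terms of the sphere spectrum. Away from $2$, it is the homology of $\Omega^2_0\bbS^2\times\Omega^2_0Q\bbS^0$. For every $d$ and every odd prime $p$, we obtain a product decomposition involving the $p$-completed classifying spaces of the symmetric groups, and we compute all the stable mod $p$ Betti numbers when $d<2p$.
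\end{abstract}
\maketitle

\section{Introduction}
A \emph{simple cover} of degree $d$ is a connected $d$-sheeted branched cover of the disc whose local monodromies are transpositions, together with a numbering of the sheets over a boundary point. The simple covers with $n$ branch points form a \emph{Hurwitz space}, which is a finite covering of the configuration space of $n$ points. Following work of Ellenberg, Venkatesh and Westerland \cite{EVW1}, Landesman and Levy \cite{LL2} proved that the $i$th integral homology group of a component depends neither on the component nor on $n$, once $n$ is large. These stable groups are the homology groups of a connected loop space $\mH_d$. Landesman and Levy also proved that
\[
H_*\big(\mH_d;\bbZ[\tfrac1{d!}]\big)\,\cong\,H_*\big(\Omega^2_0\bbS^2;\bbZ[\tfrac1{d!}]\big).
\]
Here the subscript $0$ indicates the component of the constant map, and the right-hand side is the stable homology of the braid groups \cite{Seg}.

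This leaves the problem of finding the stable homology at the primes $p\le d$. The earlier results known to us are of two kinds. There is information on the first homology group, from Picard groups for $d\le5$ \cite{CL} and from link invariants \cite{Nos}. There is also Clauwens' computation for dihedral quandles \cite{Cla}, which for $d=3$ concerns a delooping of $\mH_3$. In this note, we solve the problem in two regimes.

The first is that of large degree. Let $Q\bbS^k=\operatorname{colim}\Omega^n\bbS^{n+k}$, and write $\pi_k^s$ for the $k$th stable stem. The surjection $\bbZ\times S_2\to S_2$ that is non-trivial on both factors defines a double cover of $\bbS^1\times\bbR P^\infty$. Its class in stable cohomotopy determines a map
\[
\theta\colon\Sigma^2\bbR P^\infty_+\longrightarrow Q\bbS^1,
\]
see Definition \ref{def:theta}. Let $L$ be the base component of the homotopy fibre of $\theta$.

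\begin{Thm}\label{thm:large}
For $d\ge2i+6$, we have
\begin{align*}
H_i(\mH_d;\bbZ)\,&\cong\,H_i(\Omega^2_0L;\bbZ),\\
H_i\big(\mH_d;\bbZ[\tfrac12]\big)\,&\cong\,H_i\big(\Omega^2_0\bbS^2\times\Omega^2_0Q\bbS^0;\bbZ[\tfrac12]\big),
\end{align*}
and, if $i\geq1$,
\[
\pi_i(\mH_d)\otimes\bbZ[\tfrac12]\,\cong\,\big(\pi_{i+2}(\bbS^2)\oplus\pi^s_{i+2}\big)\otimes\bbZ[\tfrac12].
\]
\end{Thm}

So every stable stem contributes its odd part to Hurwitz space. We prove a version of this result for every cycle type. For covers branched in $3$-cycles, it shows that the $2$-primary parts of the stems occur as well.

The second regime is that of fixed degree. For an odd prime $p$, let $P_d=(BS_d)^\wedge_p$ be the $p$-completed classifying space, and let $F_d$ be the homotopy fibre of $P_{d-2}\to P_d$.

\begin{Thm}\label{thm:fixed}
For every $d\ge2$ and every odd prime $p$, there is a $p$-local equivalence
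\[
\mH_d\,\longrightarrow\,\Omega^2P_d\times\Omega^2_0\Sigma^2(F_d)_+.
\]
If $d\not\equiv0,1\pmod p$, then the second factor is $\Omega^2_0\bbS^2$.
\end{Thm}

For $p\le d$, it follows that the $p$-local stable homology first differs from that of the braid groups in degree $2p-5$. For $d<2p$, we obtain the full mod $p$ Poincar\'e series.

Two things are not done here. At the prime $2$, we say nothing new outside the range $d\ge2i+6$. Also, for $d\ge2p$ our answer is a homotopy type, and a closed formula for its Betti numbers would require one for $\Omega^2P_d$.

\section{Hurwitz spaces and double loop spaces}\label{sec:background}
Let $G$ be a discrete group and $g\in G$. We write $c$ for the conjugacy class of $g$ and $C$ for its centralizer. We put $x^y=y^{-1}xy$ and compose loops from left to right. For $r\ge0$, let $D_r=[0,r]\times[0,1]$. Fundamental groups of subsets of $D_r$ are based at the bottom edge.

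\begin{Def}
Let $\Hur_n$ be the space of triples $(r,\xi,\varphi)$, where $\xi$ is a set of $n$ interior points of $D_r$, and
\[
\varphi\colon\pi_1(D_r\setminus\xi)\longrightarrow G
\]
sends the positively oriented loops around the points of $\xi$ into $c$. This is a covering of the space of pairs $(r,\xi)$, with fibre $c^n$. Placing rectangles side by side makes $M=\coprod_n\Hur_n$ a topological monoid. The \emph{stable Hurwitz space} is
\[
\mH(G,c)\,=\,\Omega_0BM.
\]
For the transpositions in $S_d$, we denote it by $\mH_d$.
\end{Def}

Assume for the moment that $G$ is finite and generated by $c$. Let $\CHur_n\subset\Hur_n$ be the part where $\varphi$ is surjective, and let $[h]$ be the component of $\Hur_1$ with monodromy $h\in c$.

\begin{Thm}[\cite{LL2}]\label{thm:LL}
For each $i$ and all sufficiently large $n$, multiplication by any $[h]$ is an isomorphism $H_i(\CHur_n;\bbZ)\to H_i(\CHur_{n+1};\bbZ)$.
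\end{Thm}

Let $k$ be the order of $g$, and put $v=\prod_{h\in c}[h]^k$. Each $[h]^k$ has trivial boundary monodromy, so sliding it past another rectangle shows that it is central in $H_*(M)$. Every $[h]$ divides $v$, and multiplication by $v$ takes values in $\coprod_n\CHur_n$. The group completion theorem \cite{MS} gives $H_*(\Omega BM)=H_*(M)[v^{-1}]$. Hence every component of $\CHur_n$ has $i$th homology group $H_i(\mH(G,c))$ for large $n$. This is our only use of Theorem \ref{thm:LL}.

We now return to an arbitrary group $G$.

\begin{Def}
Let $A(G,c)$ be the homotopy pushout of
\[
BG\,\longleftarrow\,B(\bbZ\times C)\,\longrightarrow\,BC,
\]
where the left map is induced by $(k,y)\mapsto g^ky$ and the right map by the projection.
\end{Def}

In other words, $A(G,c)$ is obtained from $BG$ by attaching $D^2\times BC$ along $\bbS^1\times BC$. Its fundamental group is $G/\langle c\rangle$. The rest of this section proves the following result.

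\begin{Thm}\label{thm:scanning}
There is a weak equivalence $\mH(G,c)\simeq\Omega^2_0A(G,c)$.
\end{Thm}

This model is not new. It goes back to the preprint \cite{EVW2}, which was withdrawn for other reasons, and related deloopings appear in \cite{RW2,Bia,LL1}. We include a proof so as not to depend on that preprint, and because we need infinite groups. The proof passes through the rack space of Fenn, Rourke and Sanderson \cite{FRS} and a monoid studied by Clauwens \cite{Cla}. The following standard fact will be used throughout.

\begin{Lem}[\cite{Pup}]\label{lem:Puppe}
Let $X$ be the homotopy pushout of a span $X_1\leftarrow X_0\to X_2$.
\begin{enumerate}
\item The homotopy fibre of a map from $X$ to a connected space is the homotopy pushout of the homotopy fibres of its restrictions to the $X_i$.
\item If a span $Y_\bullet$ with homotopy pushout $Y$ maps to $X_\bullet$, and both squares are homotopy cartesian, then $Y\to X$ has the same homotopy fibres as the maps $Y_i\to X_i$.
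\end{enumerate}
\end{Lem}

The \emph{rack space} $R$ is the realization of the semi-cubical set with $n$-cubes $c^n$ and faces
\begin{align*}
\partial_i^0(h_1,\dots,h_n)&=(h_1,\dots,h_{i-1},h_{i+1},\dots,h_n),\\
\partial_i^1(h_1,\dots,h_n)&=(h_1^{h_i},\dots,h_{i-1}^{h_i},h_{i+1},\dots,h_n).
\end{align*}

\begin{Lem}\label{lem:rack}
There is a weak equivalence $BM\simeq R$.
\end{Lem}

\begin{proof}
Let $(r,\xi,\varphi)$ be a point of $M$. An \emph{$n$-arc system} is an isotopy class of $n$ disjoint embedded arcs $\alpha_1,\dots,\alpha_n$, which run from the top edge of $D_r$ to points of $\xi$ and otherwise avoid $\xi$ and the boundary. We number them from left to right along the top edge. Let $E_n$ be the covering space of $M$ whose fibres are the sets of $n$-arc systems.

Let $\partial_i^0\colon E_n\to E_{n-1}$ forget $\alpha_i$. Let $\partial_i^1$ erase $\alpha_i$ together with its endpoint $x$, the new monodromy being
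\[
\pi_1\big(D_r\setminus(\xi\setminus x)\big)\,\cong\,\pi_1\big(D_r\setminus(\xi\cup\alpha_i)\big)\longrightarrow\pi_1(D_r\setminus\xi)\longrightarrow G.
\]
This makes $E_\bullet$ a semi-cubical space, and $M$ acts on it by adding rectangles on the left.

We first show that $|E_\bullet|$ is weakly contractible. Filter it by the number $\ell$ of branch points, which $\partial^0_i$ preserves and $\partial^1_i$ lowers. Over a point of $\Hur_\ell$, take a cube $[0,1]^n$ for each $n$-arc system, and glue these cubes along the faces $t_i=0$. The result is a cone. Its base is the union of the faces $t_i=1$, and is homeomorphic to the arc complex, whose $(n-1)$-simplices are the $n$-arc systems. The $\ell$th stage of the filtration is obtained from the previous one by attaching this bundle of cones along the bundle of bases. For $\ell\ge1$, the arc complex is contractible \cite[Thm.~2.48]{Dam}. Therefore $|E_\bullet|\simeq\Hur_0\simeq\pt$.

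Next, we label the arc $\alpha_j$ by the monodromy $h_j$ of the following loop: go up the right edge, left along the top edge, down $\alpha_j$, around its endpoint, and back the same way. The labels define an $M$-invariant map $E_n\to c^n$. Forgetting $\alpha_i$ does not change the other labels. After erasing $\alpha_i$, the loops with $j<i$ must make a clockwise detour around its endpoint, which replaces $h_j$ with $h_j^{h_i}$. So the labels define a map of semi-cubical spaces.

The braid group on $\ell$ strands acts transitively on the $n$-arc systems, with stabilizer the braid group on $\ell-n$ strands. Adding, on the right, a rectangle with $n$ vertical arcs and prescribed labels is therefore an $M$-equivariant weak equivalence $M\times c^n\to E_n$. It follows that $B(\pt,M,E_n)\to c^n$ is a weak equivalence, and
\[
BM\,\simeq\,B(\pt,M,|E_\bullet|)\,=\,|B(\pt,M,E_\bullet)|\,\simeq\,R.\qedhere
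\]
\end{proof}

Let $N$ be the monoid generated by $G$ and by paths $\gamma_h(t)$, for $h\in c$ and $t\in[0,1]$, subject to
\[
\gamma_h(0)=1,\qquad\gamma_h(1)=h,\qquad\gamma_h(t)\,y=y\,\gamma_{h^y}(t)\quad(y\in G).
\]
It is a cubical complex with cells $y\,\gamma_{h_1}(t_1)\cdots\gamma_{h_n}(t_n)$. The group $G$ acts freely on the left, and $G\backslash N=R$.

\begin{Lem}\label{lem:monoid}
There is a weak equivalence $N\simeq\Omega A(G,c)$.
\end{Lem}

\begin{proof}
Extend $\gamma=\gamma_g$ to the real line by $\gamma(t+1)=g\gamma(t)$. This path commutes with $C$. Let $\bbZ\times C$ act on $\bbR\times N$ by $(k,y)(t,x)=(t+k,yx)$. The maps $\bbR\times N\to N$ given by
\[
a(t,x)=\gamma(t)x\qquad\text{and}\qquad b(t,x)=x
\]
are homotopy equivalences. They are equivariant for the two homomorphisms in the definition of $A(G,c)$. Hence the span
\[
G\backslash N\,\xleftarrow{\ a\ }\,\bbS^1\times(C\backslash N)\,\xrightarrow{\ b\ }\,C\backslash N
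\]
maps to the span defining $A(G,c)$, and both squares are homotopy cartesian with fibre $N$. By Lemma \ref{lem:Puppe}, it suffices to show that its homotopy pushout
\[
T\,=\,R\,\cup_a\,\big(D^2\times(C\backslash N)\big)
\]
is contractible.

The $k$-cells of $C\backslash N$ are indexed by tuples $(Cy,h_1,\dots,h_k)$. For such an open cell $e$, the map $a$ sends $(0,1)\times e$ homeomorphically onto the open cell $(g^y,h_1,\dots,h_k)$ of $R$. Every cell of $R$ of positive dimension arises exactly once in this way. Put
\[
T_k\,=\,R^{(k)}\cup\big(D^2\times(C\backslash N)^{(k-1)}\big).
\]
Then $T_0$ is a point, and $T_{k+1}$ is obtained from $T_k$ by adding the cells $D^2\times e$ together with their free faces $a((0,1)\times e)$. So $T_{k+1}$ deformation retracts onto $T_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scanning}]
Since $N\to R$ is a covering, the two lemmas give
\[
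\Omega_0BM\,\simeq\,\Omega_0R\,\simeq\,\Omega_0N\,\simeq\,\Omega^2_0A(G,c).\qedhere
\]
\end{proof}

\section{Covers of fixed degree}\label{sec:fixed}
We begin with a splitting that holds for all finite groups. For $H$ finite, recall that $BH\to BH^\wedge_p$ is an isomorphism in $\bbZ_{(p)}$-homology, and that $\pi_1(BH^\wedge_p)$ is the largest quotient of $H$ that is a $p$-group \cite[III.1]{AKO}.

\begin{Thm}\label{thm:tame}
Let $G$ be finite and generated by $c$, and let $p$ be a prime not dividing the order of $g$. Let $F$ be the homotopy fibre of $j\colon BC^\wedge_p\to BG^\wedge_p$. Then there is a map
\[
\mH(G,c)\,\longrightarrow\,\Omega^2_0BG^\wedge_p\times\Omega^2_0\Sigma^2F_+
\]
inducing isomorphisms on $\pi_*\otimes\bbZ_{(p)}$ and on $H_*(-;\bbZ_{(p)})$.
\end{Thm}

\begin{proof}
The subgroup $\langle g\rangle$ is central in $C$ and has order prime to $p$. So $BC\to B(C/\langle g\rangle)$ is a mod $p$ homology isomorphism, and $BC\to BC^\wedge_p$ factors through it up to homotopy. The homomorphisms $(k,y)\mapsto g^ky$ and $(k,y)\mapsto y$ from $\bbZ\times C$ to $C$ agree modulo $\langle g\rangle$. We therefore have a homotopy commutative diagram
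\begin{center}
\begin{tikzcd}[column sep=large]
BG\arrow[d] & \bbS^1\times BC\arrow[l]\arrow[r]\arrow[d] & BC\arrow[d]\\
BG^\wedge_p & \bbS^1\times BC^\wedge_p\arrow[l,"j\circ\mathrm{pr}"']\arrow[r,"\mathrm{pr}"] & BC^\wedge_p.
\end{tikzcd}
\end{center}
Let $A'$ be the homotopy pushout of the bottom row. The induced map $A(G,c)\to A'$ is an isomorphism in $\bbZ_{(p)}$-homology. Since $G$ is generated by $c$, whose elements have order prime to $p$, the spaces $A(G,c)$, $BG^\wedge_p$ and $A'$ are simply connected. So this map is an isomorphism on $\pi_*\otimes\bbZ_{(p)}$.

The maps $\mathrm{id}$, $j\circ\mathrm{pr}$ and $j$ define a retraction $A'\to BG^\wedge_p$. By Lemma \ref{lem:Puppe}, its homotopy fibre is the homotopy pushout of
\[
\pt\,\longleftarrow\,\bbS^1\times F\,\longrightarrow\,F,
\]
which is $\Sigma^2F_+$. A fibration with a section splits after looping, so
\[
\Omega A'\,\simeq\,\Omega BG^\wedge_p\times\Omega\Sigma^2F_+.
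\]
Loop once more and apply Theorem \ref{thm:scanning}. The assertion on homology follows from that on homotopy groups, because both sides are connected loop spaces.
\end{proof}

We shall use the following facts about the symmetric groups.

\begin{Thm}[\cite{Nak}]\label{thm:Nakaoka}
The map $H_i(S_d;\bbZ)\to H_i(S_{d+1};\bbZ)$ is always injective, and it is bijective for $d\ge2i$. For an odd prime $p\le d$, the first non-zero group $H_i(S_d;\bbZ_{(p)})$ of positive degree is $H_{2p-3}(S_d;\bbZ_{(p)})\cong\bbZ/p$.
\end{Thm}

If $p\nmid d$, the transfer shows that $H_*(S_{d-1};\bbZ_{(p)})\to H_*(S_d;\bbZ_{(p)})$ is also surjective. So $P_{d-1}\to P_d$ is an equivalence in that case.

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
The centralizer of a transposition is $S_2\times S_{d-2}$, so $BC^\wedge_p\simeq P_{d-2}$. The space $P_d$ is $(2p-4)$-connected, so $\Omega^2P_d$ is connected. Now apply Theorem \ref{thm:tame}. If $p$ divides neither $d$ nor $d-1$, then $F_d$ is contractible.
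\end{proof}

\begin{Cor}
Let $p\le d$ be an odd prime. Then
\[
H_i(\mH_d;\bbZ_{(p)})\,\cong\,
\begin{cases}
H_i(\Omega^2_0\bbS^2;\bbZ_{(p)})&\text{if }i<2p-5,\\
H_i(\Omega^2_0\bbS^2;\bbZ_{(p)})\oplus\bbZ/p&\text{if }i=2p-5.
\end{cases}
\]
\end{Cor}

\begin{proof}
The first non-zero homotopy group of $\Omega^2P_d$ is $\bbZ/p$, in degree $2p-5$. The space $F_d$ is $(2p-5)$-connected, and $\Sigma^2(F_d)_+\simeq\bbS^2\vee\Sigma^2F_d$. Hence $\Omega^2_0\bbS^2\to\Omega^2_0\Sigma^2(F_d)_+$ is $(2p-5)$-connected and has a left inverse. It is thus a homology isomorphism through degree $2p-5$. The K\"unneth theorem completes the proof.
\end{proof}

\section{Covers of large degree}\label{sec:large}
In this section, $g\in S_m$ is a permutation without fixed points, $m\geq2$, and $C_0$ is its centralizer in $S_m$. For $m\le d\le\infty$, let $c_d$ be the class of $g$ in $S_d$, where $S_\infty=\bigcup_dS_d$. The centralizer of $g$ in $S_d$ is $C_0\times S_{d-m}$. The monoid $M$ for $S_\infty$ is the union of those for the $S_d$, so
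\[
H_*(\mH(S_\infty,c_\infty))\,=\,\operatorname{colim}_dH_*(\mH(S_d,c_d)).
\]

\subsection{The plus construction}
Let $Q$ be the base component of $Q\bbS^0$, and let $\beta_d\colon BS_d\to Q$ be the Barratt--Priddy--Quillen map, translated into that component. These maps take block sum to loop sum. The map $\beta_\infty$ is a plus construction \cite{BP,MS}. In particular, it is a homology isomorphism for every local system on $Q$. On fundamental groups, $\beta_d$ is the sign homomorphism $S_d\to\pi_1^s$.

\begin{Def}\label{def:theta}
Put $K=BC_0$, and let $u$ be the composite
\[
\bbS^1\times K\,=\,B(\bbZ\times C_0)\,\longrightarrow\,BS_m\,\xrightarrow{\ \beta_m\ }\,Q,
\]
whose first map is induced by $(k,y)\mapsto g^ky$. Let $u_0$ be the restriction of $u$ to $\pt\times K$. The difference $u-u_0\circ\mathrm{pr}$ descends to a map $\Sigma K_+\to Q$. We write
\[
\theta_g\colon\Sigma^2K_+\longrightarrow Q\bbS^1
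\]
for its adjoint, and $L_g$ for the base component of the homotopy fibre of $\theta_g$.
\end{Def}

On the bottom cell $\bbS^2$, the map $\theta_g$ is the Hopf class $\eta$ if $g$ is odd, and it is null if $g$ is even. For a transposition, we recover the map $\theta$ and the space $L$ of the introduction. Fibring a classifying space over the Thom space of its deepest stratum is a familiar device in the cobordism theory of singular maps; see \cite{Nag} for branched coverings.

\begin{Thm}\label{thm:limit}
There are maps $A(S_d,c_d)\to L_g$ with the following properties.
\begin{enumerate}
\item For $d=\infty$, the map is a weak equivalence. Hence $\mH(S_\infty,c_\infty)\simeq\Omega^2_0L_g$.
\item If $g$ is a transposition, the map is $\lfloor d/2\rfloor$-connected.
\end{enumerate}
\end{Thm}

\begin{proof}
Compatibility with block sum gives a homotopy commutative diagram
\begin{center}
\begin{tikzcd}[column sep=large]
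BS_d\arrow[d,"\beta_d"'] & \bbS^1\times K\times BS_{d-m}\arrow[l]\arrow[r]\arrow[d,"\mathrm{id}\times\beta_{d-m}"] & K\times BS_{d-m}\arrow[d,"\mathrm{id}\times\beta_{d-m}"]\\
Q & \bbS^1\times K\times Q\arrow[l,"u+\mathrm{id}"']\arrow[r,"\mathrm{pr}"] & K\times Q.
\end{tikzcd}
\end{center}
For $d=\infty$, it suffices to check commutativity on finite subcomplexes, since $Q$ has finite homotopy groups. The homotopy pushout of the top row is $A(S_d,c_d)$.

The bottom row lies over the span $\pt\leftarrow\bbS^1\times K\to K$, and both squares are homotopy cartesian. By Lemma \ref{lem:Puppe}, its homotopy pushout is the total space of the principal $Q$-fibration over
\[
\Sigma^2K_+\,=\,(D^2\times K)/(\bbS^1\times K)
\]
with clutching function $u$. Changing the trivialization over $D^2\times K$ by $u_0$ replaces $u$ with $u-u_0\circ\mathrm{pr}$. This fibration is therefore classified by $\theta_g$, and its total space is $L_g$.

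By van Kampen's theorem, the induced map on fundamental groups is
\[
S_d/\langle c_d\rangle\,\longrightarrow\,\pi^s_1/\langle\operatorname{sgn}(g)\rangle.
\]
For $d=\infty$, this is an isomorphism, because the only non-trivial normal subgroups of $S_\infty$ are $A_\infty$ and $S_\infty$. In this case, the three vertical maps are homology isomorphisms for all local systems pulled back from $L_g$. By Mayer--Vietoris, so is the map of pushouts. This proves (1).

If $g$ is a transposition, both pushouts are simply connected. By Theorem \ref{thm:Nakaoka}, the map $\beta_d$ is an isomorphism on $H_i$ for $i\le d/2$. The map
\[
H_i\big(A(S_d,c_d),BS_d\big)\,=\,H_{i-2}(K\times BS_{d-2})\,\longrightarrow\,H_{i-2}(K\times Q)\,=\,H_i(L_g,Q)
\]
is an isomorphism for $i\le d/2+1$. By the five lemma, $A(S_d,c_d)\to L_g$ is an isomorphism on $H_i$ for $i\le d/2$. Whitehead's theorem now gives (2).
\end{proof}

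\begin{Thm}\label{thm:split}
Let $\Lambda=\bbZ[1/|C_0|]$. There is a map
\[
\Omega^2_0\bbS^2\times\Omega^2_0Q\bbS^0\,\longrightarrow\,\Omega^2_0L_g
\]
inducing isomorphisms on $\pi_*\otimes\Lambda$ and on $H_*(-;\Lambda)$.
\end{Thm}

\begin{proof}
If $g$ is even, let $j\colon\bbS^2\to\Sigma^2K_+$ be the inclusion of the bottom cell. If $g$ is odd, let $j$ be twice this inclusion; in that case $g\in C_0$ has even order, so $2$ is invertible in $\Lambda$. In both cases, $j$ is a $\Lambda$-homology isomorphism of simply connected spaces, and $\theta_g\circ j$ is null, since $2\eta=0$.

The pullback of $L_g$ along $j$ is therefore $\bbS^2\times Q$. Comparing the two long exact sequences shows that $\bbS^2\times Q\to L_g$ is an isomorphism on $\pi_i\otimes\Lambda$ for $i\geq2$. Apply $\Omega^2_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
By Theorems \ref{thm:scanning} and \ref{thm:limit}(2), we have a $(\lfloor d/2\rfloor-2)$-connected map $\mH_d\to\Omega^2_0L$. It is an isomorphism on $\pi_i$ and on $H_i$ for $d\ge2i+6$. The remaining assertions follow from Theorem \ref{thm:split}, with $C_0=S_2$.
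\end{proof}

\begin{Rem}
The factor $\Omega^2_0Q\bbS^0$ also gives the stable homology of the moduli spaces of framed surfaces \cite{RW1}. Away from $2$, simple covers thus have the stable homology of the product of a configuration space with such a moduli space.
\end{Rem}

\subsection{The third stem}
We illustrate the integral statement in degree one. The group $H_1(\Omega^2_0L_g)=\pi_3(L_g)$ fits into the exact sequence
\[
\pi_4(\Sigma^2K_+)\longrightarrow\pi_3^s\longrightarrow\pi_3(L_g)\longrightarrow\pi_3(\Sigma^2K_+)\longrightarrow\pi_2^s,
\]
whose first map factors through $\pi_2^s(K_+)$. We have $\pi_3(\Sigma^2K_+)\cong\bbZ\oplus H_1(K)$.

\begin{Exa}
Let $g$ be a transposition. The group $\pi_2^s(\bbR P^\infty_+)$ is generated by multiples of $\eta$, so the image of the first map lies in $\eta\pi_2^s=\langle\eta^3\rangle$. It contains $\eta^3$, which comes from $\pi_4(\bbS^2)$. Its cokernel is therefore $\bbZ/12$.

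The last map sends the generator of $\bbZ$ to $\eta^2$. It does the same to the generator of $H_1(K)=\bbZ/2$. Indeed, on $\bbS^1\times\bbR P^1$, the map $u$ is the multiplication of the circle followed by $\eta$, and the Hopf construction on that multiplication is $\eta$. So the kernel of the last map is infinite cyclic, and $H_1(\Omega^2_0L)\cong\bbZ\oplus\bbZ/12$.
\end{Exa}

\begin{Exa}
Let $g$ be a $3$-cycle. Then $\theta_g$ is null on the bottom cell, and the reduced group $\pi_2^s(B\bbZ/3)$ vanishes. Both outer maps are therefore zero, and we obtain
\[
0\longrightarrow\pi_3^s\longrightarrow H_1(\mH(S_\infty,c_\infty))\longrightarrow\bbZ\oplus\bbZ/3\longrightarrow0.
\]
Epa and Ganter \cite[\S5]{EG} describe the first stages of the Whitehead tower of $Q$ by the alternating groups and their spin covers $\widetilde A_n$. They show that $\pi_3^s\cong H_3(\widetilde A_\infty)\cong\bbZ/24$ is generated by the fundamental class of $\bbS^3/\widetilde A_4$. The tetrahedral space form thus gives a class of exact order $24$ in the stable first homology of these Hurwitz spaces. One step lower in the tower, the group $\pi_2^s\cong H_2(A_\infty)$ carries the spin invariant of Fried and Serre \cite{Ser}.
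\end{Exa}

\section{Explicit computations}\label{sec:explicit}
We now evaluate Theorem \ref{thm:fixed} for $d<2p$. All homology in this section has coefficients in $\bbF_p$, with $p$ odd. By \cite[III]{CLM}, the Poincar\'e series of $\Omega^2\bbS^{2n+1}$ is
\[
b_n(t)\,=\,\prod_{k\ge0}\big(1+t^{2np^k-1}\big)\prod_{k\ge1}\big(1-t^{2np^k-2}\big)^{-1}.
\]
In particular, $b_1$ is the series of $\Omega^2_0\bbS^2\simeq\Omega^2\bbS^3$. The next lemma is known; see \cite{Lev} for the homotopy type and \cite{CMN} for the homology.

\begin{Lem}\label{lem:sphere}
The space $\Omega P_p$ is the homotopy fibre of the degree $p$ map of the $p$-completed sphere $\bbS^{2p-3}$. The Poincar\'e series of $\Omega P_p$ and $\Omega^2P_p$ are, respectively,
\[
f(t)\,=\,\frac{1+t^{2p-3}}{1-t^{2p-4}}\qquad\text{and}\qquad\frac{b_{p-2}(t)}{1-t^{2p-4}}.
\]
\end{Lem}

\begin{proof}
Let $H=\bbZ/p\rtimes\bbF_p^\times$ be the Sylow normalizer in $S_p$, so that $BH^\wedge_p\simeq P_p$. Let $S=\bbS^{2p-3}$ be the unit sphere in the complex representation of $H$ induced from a faithful character of $\bbZ/p$. The subgroup $\bbZ/p$ acts freely on $S$. An element $a\in\bbF_p^\times$ acts on the group $\bbZ/p$ in degree $2k-1$ of the integral homology of the quotient by $a^k$, for $1\le k\le p-2$, and it fixes the fundamental class.

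Hence the Borel construction $S_{hH}$ has the $\bbZ_{(p)}$-homology of $S$, and $S\to S_{hH}$ has degree $p$ times a unit. The fibration $S\to S_{hH}\to BH$ is orientable, so it is preserved by $p$-completion \cite[II.5.1]{BK}. Since $H$ has no quotient of order $p$, the completed total space is simply connected. It is therefore a completed sphere, which proves the first assertion.

With $S$ now completed, we get a principal fibration $\Omega S\to\Omega P_p\to S$, and its loop fibration $\Omega^2S\to\Omega^2P_p\to\Omega S$. In both, the bottom class of the base transgresses to $p$ times the bottom class of the fibre, which is zero. The first Serre spectral sequence is one of $H_*(\Omega S)$-modules. The second is one of algebras, and $H_*(\Omega S)$ is generated by its bottom class. So both collapse.
\end{proof}

Define integers $a_j$ by
\[
\prod_{j\text{ odd}}(1+t^j)^{a_j}\prod_{j\text{ even}}(1-t^j)^{-a_j}\,=\,\frac1{1-tf(t)}.
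\]

\begin{Thm}\label{thm:series}
Let $h_d(t)$ be the mod $p$ Poincar\'e series of $\mH_d$.
\begin{enumerate}
\item If $d<p$, then $h_d=b_1$.
\item If $d=p$ or $d=p+1$, then
\[
h_d(t)\,=\,\frac{b_{p-2}(t)}{1-t^{2p-4}}\prod_{j\ge3\text{ odd}}\big(1-t^{j-1}\big)^{-a_j}\prod_{j\text{ even}}b_{j/2}(t)^{a_j}.
\]
\item If $p+2\le d<2p$, then
\[
h_d(t)\,=\,\frac{b_1(t)\,b_{p-2}(t)}{1-t^{2p-4}}.
\]
\end{enumerate}
The radius of convergence is $1$ in the first and third cases, and is less than $1$ in the second.
\end{Thm}

\begin{proof}
The space $P_d$ is contractible for $d<p$, and is equivalent to $P_p$ for $p\le d<2p$. So (1) and (3) follow from Theorem \ref{thm:fixed} and Lemma \ref{lem:sphere}.

In case (2), the space $P_{d-2}$ is contractible, and $F_d\simeq\Omega P_p$ has Poincar\'e series $f$. By Cohen's theorem \cite[III.3]{CLM}, the Betti numbers of $\Omega^2_0\Sigma^2F_+$ depend only on those of the connected space $F$. We may therefore replace $F_d$ with a wedge of spheres $W$ having the same series.

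By the Hilton--Milnor theorem and Serre's $p$-local splitting $\Omega\bbS^{2k}\simeq\bbS^{2k-1}\times\Omega\bbS^{4k-1}$, the space $\Omega\Sigma^2W_+$ is $p$-locally a weak product of spheres $\bbS^j$ with $j$ odd and loop spaces $\Omega\bbS^{j+1}$ with $j$ even. Its homology is a tensor algebra with series $(1-tf(t))^{-1}$, so the factor indexed by $j$ occurs $a_j$ times. Looping once more and passing to the base component gives (2).

The products defining the $b_n$ converge for $|t|<1$. On the other hand, $1-tf(t)$ has a zero in $(0,1)$, so $\sum a_jt^j$ has radius of convergence less than $1$. In case (2), the coefficient of $t^{j-1}$ in $h_d$ is at least $a_j$ for $j\geq2$. This proves the last assertion.
\end{proof}

\begin{Exa}
For $p=3$, we find $a_1=a_2=a_3=1$, $a_4=2$ and $a_5=3$. Hence
\begin{align*}
h_3(t)=h_4(t)\,&=\,1+2t+3t^2+6t^3+14t^4+\cdots,\\
h_5(t)\,&=\,1+2t+2t^2+2t^3+4t^4+\cdots,
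\end{align*}
whereas the braid groups give $b_1(t)=1+t+t^4+\cdots$.
\end{Exa}

\end{document}
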